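\documentclass[leqno,10pt]{article}
\usepackage[centertags]{amsmath}
\usepackage{amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\lapi}{\Delta_\infty}
\newcommand{\lapih}{\Delta_\infty^h}
\newcommand{\PP}{\mathrm P}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{\bf Critical sets and sign-changing solutions\\ for equations driven by the infinity-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the critical set of a nonconstant infinity-harmonic function in $\R^d$ has codimension at least two. Off a set of codimension three the vanishing order takes one of the discrete values known in the plane, yet in $\R^3$ there are homogeneous solutions for a whole interval of degrees. The method also applies to sign-changing solutions of $u_t=\lapih u$ with zero Dirichlet data: $t^{1/(h-1)}\|u(t)\|_\infty$ is nondecreasing, and in a ball the only stable profiles are the friendly giant and its negative.
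\end{abstract}

\section{Introduction}

This paper is about the oscillation of solutions of the equation
\begin{equation}\label{E:par}
 u_t=\lapih u:=|Du|^{h-3}\langle D^2u\,Du,Du\rangle,\qquad h>1,
\end{equation}
and of its stationary states, the infinity-harmonic functions,
\begin{equation}\label{E:ell}
 \lapi u:=\langle D^2u\,Du,Du\rangle=0 .
\end{equation}
The space variable ranges over an open set $\Omega\subset\R^d$, $d\ge2$, and solutions are meant in the viscosity sense.

Portilheiro and V\'azquez \cite{PV} showed that nonnegative solutions of \eqref{E:par} with zero Dirichlet data approach a separable solution, the friendly giant; see \cite{AJK,LS} for $h=3$. They also found radial separable solutions that oscillate like a sine. They asked what happens for data that change sign, and whether a ball admits stable nonradial profiles.

The local form of the problem is to describe a solution of \eqref{E:ell} near a critical point, where the equation degenerates completely. Smooth nonconstant solutions have no such points \cite{A1,E}, but viscosity solutions do, as Aronsson's example $|x_1|^{4/3}-|x_2|^{4/3}$ shows \cite{A2}. Solutions are $C^{1,\alpha}$, by Evans and Savin \cite{ES} in the plane and by the recent preprint \cite{OA} in all dimensions, so the critical set
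\[
 \mathcal C(u):=\{x: Du(x)=0\}
\]
is closed. In the plane, Xu \cite{X} has proved that it is discrete and that the vanishing order at a critical point is one of the \emph{planar orders}
\[
 j^2/(2j-1),\qquad j=2,3,\dots
\]
His proof uses a duality with inverse mean curvature flow that is specific to two dimensions. For linear equations, critical sets are known to have codimension two in every dimension; see \cite{CNV,NV}. That theory rests on Almgren's monotonicity formula, whose extension to the $p$-Laplacian is already a major obstacle when $d\ge3$ \cite{Z}.

We treat both problems by one method. Oscillating solutions in one or two variables remain solutions when they are rotated, and they give a sharp upper bound for the gradient and a sharp lower barrier at the same time. Together these replace the monotonicity formula.

\subsection{Main results}

\begin{theorem}[Size of the critical set]\label{T:crit}
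If $u$ is nonconstant and infinity-harmonic in a connected open set of $\R^d$, then $\mathcal C(u)$ has Hausdorff dimension at most $d-2$. More precisely, if $u$ is infinity-harmonic in $B_4$ and $0<\osc_{B_4}u\le\Lambda\osc_{B_1}u$, then for every $\eps>0$
\[
 \bigl|\{x:\dist(x,\mathcal C(u)\cap B_1)<r\}\bigr|\le C(d,\Lambda,\eps)\,r^{2-\eps},\qquad 0<r\le1 .
\]
\end{theorem}

Thus all level sets are $C^{1,\alpha}$ hypersurfaces outside one closed set of codimension two. Aronsson's example shows that the dimension is optimal. Next we determine how much of the planar quantization survives. Put
\[
 M(x,r):=\max_{\overline B_r(x)}|u-u(x)| .
\]

\begin{theorem}[Vanishing orders]\label{T:order}
Let $u$ be nonconstant and infinity-harmonic in a connected open set of $\R^d$.
\begin{itemize}
\item[(i)] The order $\kappa(x):=\lim_{r\to0}\log M(x,r)/\log r$ exists and is finite at every point.
\item[(ii)] The critical points whose order is not planar form a set of Hausdorff dimension at most $d-3$, which is empty if $d=2$.
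\item[(iii)] For every $k\in[4/3,3/2]$ there is a nonzero $k$-homogeneous infinity-harmonic function in $\R^3$. Hence the bound in {\rm(ii)} is attained for every $d\ge3$.
\end{itemize}
\end{theorem}

\begin{rmk}
We use \cite{ES} and \cite[Theorem~1.1]{OA} only through the statement that solutions are locally $C^{1,\alpha}$ for some $\alpha=\alpha(d)\in(0,1)$, so that $\kappa\ge1+\alpha$ on $\mathcal C(u)$. For the set $\{\kappa>1\}$, the two dimension bounds are proved independently of those papers.
\end{rmk}

We turn to the evolution. Write $\beta:=1/(h-1)$, let $\Omega$ be bounded, and consider
\begin{equation}\label{E:dir}
 u_t=\lapih u\ \text{ in }\Omega\times(0,\infty),\qquad u=0\ \text{ on }\del\Omega\times(0,\infty),\qquad u(\cdot,0)=u_0,
\end{equation}
where $u_0\in C(\overline\Omega)$ vanishes on $\del\Omega$.

\begin{theorem}[Decay rate for data of any sign]\label{T:decay}
If $u_0\not\equiv0$, then $t^\beta\|u(t)\|_\infty$ is nondecreasing and has a finite positive limit. The functions $t^\beta u(t)$ are uniformly Lipschitz continuous.
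\end{theorem}

\begin{rmk}
For $u_0\ge0$ the monotonicity holds pointwise, by B\'enilan and Crandall \cite{BC}. The theorem says that cancellation between the two signs can neither extinguish a solution nor improve its decay exponent.
\end{rmk}

A \emph{profile} is a nonzero $V\in C(\overline\Omega)$, vanishing on $\del\Omega$, such that $t^{-\beta}V$ solves \eqref{E:par}. It is \emph{stable} if $\sup_{t\ge0}\|(1+t)^\beta u(t)-V\|_\infty\to0$ as $\|u_0-V\|_\infty\to0$. The next result answers the stability question of \cite[Section~7]{PV}.

\begin{theorem}[Stable profiles in a ball]\label{T:stable}
Let $\Omega$ be a ball and $F$ its positive radial profile. Then $F$ and $-F$ are the only stable profiles. In fact, every profile is a uniform limit of initial data for which $t^\beta u(t)$ converges uniformly to $F$ or to $-F$.
\end{theorem}

Section~\ref{S:growth} proves a doubling estimate, and the size of the critical set is then read off from its case of equality in Section~\ref{S:crit}. Several ingredients are borrowed. The gradient bounds are of Modica type \cite{Mo}, and the parabolic one is proved by a two-point argument as in \cite{AX}. The choice of a radius that maximizes $r^{-k}M(x,r)$ imitates the P\'olya peaks of function theory. We also use the patching device of \cite{CGW} and the covering scheme of \cite{CNV}.

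\medskip
\noindent{\bf Notations}

Balls $B_r$ are centred at the origin, and $M(r):=M(0,r)$. The local Lipschitz constant $S(x):=\lim_{r\to0}\Lip(u;B_r(x))$ is upper semicontinuous. A subscript, as in $S_v$ or $M_v$, specifies the function. Unlike \cite{PV}, we write $\lapi$ for the operator with $h=3$.

\tableofcontents

\section{Viscosity solutions}\label{S:visc}

For \eqref{E:par} we use the definition of \cite{PV}, in which the operator is zero where the gradient vanishes. Existence for \eqref{E:dir} and the comparison principle in bounded cylinders are in \cite[Theorems~1.1 and 2.2]{PV}.

For \eqref{E:ell} we need the following standard facts \cite{J,C}. Continuous sub- and supersolutions obey the comparison principle in bounded open sets. If $u$ is a solution, then $r\mapsto\max_{\overline B_r(x)}(\pm u)$ is convex and
\begin{equation}\label{E:slope}
 S(x)\le M(x,r)/r .
\end{equation}
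In particular $M(x,r)/r$ is nondecreasing in $r$. Locally bounded families of solutions are precompact and their limits are solutions. By \eqref{E:slope},
\begin{equation}\label{E:usc}
 u_j\to u\ \text{locally uniformly},\quad x_j\to x\quad\Longrightarrow\quad\limsup S_{u_j}(x_j)\le S_u(x).
\end{equation}

We record three lemmas. The first is a test for subsolutions.

\begin{lemma}\label{L:sub}
Let $\lambda>0$. Suppose that $S_w(x)\le\lambda$ and $\max_{\overline B_s(x)}w\ge w(x)+\lambda s$ for all small $s$. If $\phi\in C^2$ touches $w$ from above at $x$, then $\lapi\phi(x)\ge0$.
\end{lemma}
\begin{proof}
We have $|D\phi(x)|\le\lambda$, and there are $|\xi_s|\le s$ with
$\lambda s\le D\phi\cdot\xi_s+\frac12\langle D^2\phi\,\xi_s,\xi_s\rangle+o(s^2)$.
Hence $\xi_s/s\to D\phi/\lambda$ and $\langle D^2\phi\,\xi_s,\xi_s\rangle\ge o(s^2)$.
\end{proof}

\begin{lemma}[Propagation of contact]\label{L:bony}
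Let $h>1$ and $b\ge0$. In an open set, let $v$ be a continuous supersolution and $w$ a smooth solution of $\lapih w+bw=0$, with $Dw\ne0$ and $v\ge w$. Then $\{v=w\}$ contains every gradient line of $w$ that meets it.
\end{lemma}
\begin{proof}
By Bony's invariance theorem \cite[Th\'eor\`eme~2.1]{Bo}, it suffices to show that $(x-y)\cdot Dw(x)=0$ whenever a small ball $\overline B_s(y)$ meets $\{v=w\}$ only at a point $x$ of its boundary. Suppose not, and put $\psi=e^{-a|\cdot-y|^2}-e^{-as^2}$. For $a$ large there is a small ball $B$ about $x$ in which $\lapih(w+t\psi)>\lapih w$ for all small $t>0$. For such $t$ we also have $w+t\psi<v$ on $\del B$, with equality at $x$. So $v-w-t\psi$ has an interior minimum, and there
$\lapih(w+t\psi)\le-bv\le-bw=\lapih w$, a contradiction.
\end{proof}

The third lemma allows Bernstein's method without differentiating the solution. Let $G(x,z)$ be smooth and positive. A \emph{characteristic} of $G$ is a solution of
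\begin{equation}\label{E:char}
 \dot x=e,\qquad\dot z=G,\qquad G\,\dot e=G_x-(G_x\cdot e)e,\qquad|e|=1 .
\end{equation}
Dots on $G$ denote derivatives along it. If $Z$ is a smooth solution of $|DZ|=G(x,Z)$, differentiation shows that the gradient lines of $Z$, lifted to its graph, are characteristics, and that
\begin{equation}\label{E:eik}
 \lapi Z=G^2\dot G .
\end{equation}

\begin{lemma}[Touching the slope from above]\label{L:touch}
Let $u$ be infinity-harmonic, and let $S(x)\le G(x,u(x))$ near $x_0$, with equality at $x_0$. Then some characteristic through $P_0=(x_0,u(x_0))$ has $\dot G=0$ and $\ddot G\ge0$ at $P_0$.
\end{lemma}
\begin{proof}
Step 1. Suppose not. Adding $|x-x_0|^4$ to $G$ changes neither $\dot G$ nor $\ddot G$ at $P_0$. By compactness of the unit sphere, we may therefore assume that near $P_0$
\begin{equation}\label{E:strict}
 S(x)\le G(x,u(x))-|x-x_0|^4,\qquad\text{and}\qquad\dot G=0\ \Longrightarrow\ \ddot G<0
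\end{equation}
along all characteristics.

Consider the Lorentz metric $G^2|dx|^2-dz^2$, with $z$ as time, in a small convex normal neighbourhood $\mathcal U$ of $P_0$. We use the following facts from \cite[Chapters~5 and 14]{ON}. Two points $P,Q\in\mathcal U$ are joined by a unique geodesic in $\mathcal U$. It depends smoothly on them, and it is timelike if some timelike curve joins them in $\mathcal U$. The null cone of a point is a smooth null hypersurface away from its vertex, that is, locally the graph of a solution of $|DZ|=G(x,Z)$. In particular, null geodesics are characteristics. Write $P\preceq Q$ if $P=Q$ or the geodesic from $P$ to $Q$ is future causal. This relation is closed.

Step 2. For small $\delta>0$ let $u_\delta=u(x_0)+(1+\delta)(u-u(x_0))$. Fix a closed ball $B$ about $x_0$ and a compact interval $I$, with $B\times I\subset\mathcal U$ and $u_\delta(B)$ interior to $I$. Maximize
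\[
 u_\delta(x)-z\qquad\text{over }x,y\in B,\ z\in I\ \text{ with }\ (y,u_\delta(y))\preceq(x,z).
\]
Let $P=(y_\delta,u_\delta(y_\delta))$ and $Q=(x_\delta,z_\delta)$ realize the maximum. Since $S_{u_\delta}(x_0)>G(P_0)$, some short chord of the graph of $u_\delta$ is timelike, so the maximum is positive. Hence $x_\delta\ne y_\delta$. The geodesic from $P$ to $Q$ is null, for otherwise $z_\delta$ could be lowered.

Parametrize it by $z$, on an interval of length $T$, and put $\varphi(z)=u_\delta(x(z))-z$. As $|x'|=1/G$, \eqref{E:strict} gives
\[
 \varphi'\le(1+\delta)S(x)/G(x,z)-1\le C|\varphi|+C\delta-c|x-x_0|^4 .
\]
The function $\varphi$ starts at zero and ends positive, so Gronwall's lemma yields $\int|x-x_0|^4\,dz\le C\delta T$. Since $T$ and $|x'|$ are bounded, both $x_\delta$ and $y_\delta$ tend to $x_0$. Fix $\delta$ so small that they are interior to $B$.

Step 3. Near $Q$ the null cone of $P$ is the graph of a function $Z$, and $u_\delta-Z$ has a local maximum at $x_\delta$. By \eqref{E:eik}, $\dot G(Q)\ge0$. Near $P$ the null cone of $Q$ is the graph of a function $\tilde Z$. We have $u_\delta\ge\tilde Z$ near $y_\delta$: a point below that graph is joined to $Q$ by a timelike geodesic, which would again allow us to lower $z_\delta$. Equality holds at $y_\delta$, so $\dot G(P)\le0$. But then \eqref{E:strict} forces $\dot G<0$ at all later points of the geodesic, including $Q$.
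\end{proof}

\section{Special solutions}\label{S:special}

\subsection{Aronsson's solutions}

Fix $k>1$ and set
\begin{equation}\label{E:L}
 n=\sqrt{k/(k-1)},\qquad L=\pi(1-1/n)\in(0,\pi),\qquad\text{so that}\qquad k=\frac{\pi^2}{L(2\pi-L)} .
\end{equation}
The planar orders correspond to $L=\pi/j$. In the complex plane consider the curve
\[
 \gamma(\tau)=\Bigl(\cos\tau+\frac in\sin\tau\Bigr)e^{-i\tau/n},\qquad0\le\tau\le\pi .
\]
Direct computation gives
\begin{equation}\label{E:gamma}
 \gamma'=-\frac{\sin\tau}k\,e^{-i\tau/n},\qquad|\gamma|^2=1-\frac{\sin^2\tau}k,\qquad(\arg\gamma)'=\frac{\sin^2\tau}{kn|\gamma|^2}.
\end{equation}
So $\arg\gamma$ increases from $0$ to $L$, and on the sector of opening $L$ we may define
\[
 U(\varrho\gamma(\tau)):=\varrho^k\cos\tau,\qquad\text{for which}\qquad DU=k\varrho^{k-1}e^{-i\tau/n}.
\]
The curves $\varrho=\text{const}$ are gradient lines on which $|DU|$ is constant. Hence $U$ is a smooth solution of \eqref{E:ell} in the open sector; it is one of the solutions of \cite{A2}. In polar coordinates $U=r^kf(\theta)$, where $f$ decreases strictly from $1$ to $-1$, and
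\begin{equation}\label{E:f}
 f(L-\theta)=-f(\theta),\qquad1-f(\theta)\sim c\,\theta^{4/3}\quad\text{as }\theta\to0,\quad c>0 .
\end{equation}
Indeed, $\gamma(\pi-\tau)=e^{iL}\overline{\gamma(\tau)}$, while $\theta$ is of order $\tau^3$ and $-f'$ is of order $\tau$.

Given a unit vector $\omega\in\R^d$, let $\theta$ be the angle between $x$ and $\omega$. Define $U_\omega$ and $\varrho$ in the cone $\{\theta\le L\}$ by rotation about $\omega$. Outside it put $U_\omega=-|x|^k$ and $\varrho=|x|$. Then
\[
 U_\omega\in C^1(\R^d),\qquad|DU_\omega|=k\varrho^{k-1},\qquad|x|\le\varrho .
\]
The function $U_\omega$ is a smooth solution in $\{0<\theta<L\}$. By Lemma~\ref{L:sub} it is a subsolution in the whole open cone $\{\theta<L\}$.

\subsection{A continuum of homogeneous solutions}

\begin{prop}\label{P:tetra}
If $0<\cos L\le1/3$, there is a nonzero $k$-homogeneous infinity-harmonic function in $\R^3$.
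\end{prop}
\begin{proof}
Choose a unit vector $(a_1,a_2,a_3)$ with positive entries and $\sum a_i^{-2}=\cos^{-2}L$. This is possible because the sum takes every value in $[9,\infty)$. With signs $s_i=\pm1$, define two sets of four unit vectors,
\[
 \mathcal T^+=\{(s_ia_i)_i:\ s_1s_2s_3=1\},\qquad\mathcal T^-=\{\cos L\,(s_i/a_i)_i:\ s_1s_2s_3=-1\}.
\]
Each vector of one set has inner product $\cos L$ with three vectors of the other, and $-3\cos L$ with the fourth. Hence $\{x:x\cdot\omega\le\cos L\text{ for all }\omega\in\mathcal T^\pm\}$ is the tetrahedron with vertices $\mathcal T^\mp$. It meets the unit sphere only at those vertices. So every unit vector outside $\mathcal T^\mp$ makes an angle less than $L$ with some vector of $\mathcal T^\pm$.

Let $\mathcal D$ be the complement of the eight closed rays through $\mathcal T^\pm$, and put
\[
 \underline u=\max_{\omega\in\mathcal T^+}U_\omega,\qquad\overline u=\min_{\omega'\in\mathcal T^-}(-U_{\omega'}).
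\]
At a point of $\mathcal D$ the maximum is attained by some $\omega$ with $\theta<L$. Thus $\underline u$ is a subsolution in $\mathcal D$, and likewise $\overline u$ is a supersolution. The angles between $\mathcal T^+$ and $\mathcal T^-$ are at least $L$, so \eqref{E:f} gives $\underline u\le\overline u$, with equality on the rays. By Perron's method, the supremum $u$ of the continuous subsolutions between $\underline u$ and $\overline u$ is a solution in $\mathcal D$. It is continuous in $\R^3$, and it is $k$-homogeneous because the admissible class is invariant under scaling.

Consider a point $x\ne0$ on the ray through $\omega\in\mathcal T^+$. We have $U_\omega\le u\le|\cdot|^k$, with equality at $x$. So $u$ inherits the subsolution property from $U_\omega$, and every test function has radial gradient at $x$. On the spherical arc from $x$ towards a vector $\omega'\in\mathcal T^-$ at angle $L$, we have $u\le-U_{\omega'}=|x|^kf(\theta)$. By \eqref{E:f}, no $C^2$ function touches $u$ from below at $x$. The rays through $\mathcal T^-$ are symmetric to these. At the origin every test function has zero gradient.
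\end{proof}

\subsection{Separation of variables}\label{S:sep}

We normalize the oscillating solutions of \cite[Section~3.2]{PV} as follows. Let $Y$ decrease strictly from $A_1$ to $-A_1$ according to
\[
 |Y'|^{h+1}=\tfrac12(h+1)\beta\,(A_1^2-Y^2),
\]
where $A_1>0$ is chosen so that this happens on the interval $[0,2]$. For $R>0$ put
\[
 A_R=A_1R^{(h+1)\beta},\qquad Y_R(s)=R^{(h+1)\beta}\,Y(s/R),\qquad F_R(x)=Y_R(\min\{|x|,2R\}).
\]
Then $Y_R(R)=0$, and on $(0,2R)$ the function $Y_R$ is smooth, with $Y_R'<0$ and $|Y_R'|^{h-1}Y_R''=-\beta Y_R$. Consequently, if $w=t^{-\beta}Y_R(\pm|x-y|+b(t))$, then
\begin{equation}\label{E:resid}
 w_t-\lapih w=t^{-\beta}\,Y_R'\,b'(t)
\end{equation}
wherever $x\ne y$ and the argument lies in $(0,2R)$.

In particular $t^{-\beta}F_R$ solves \eqref{E:par} for $0<|x|<2R$. It is also a solution at $x=0$. There its gradient vanishes and its time derivative is negative, and it has no test function from below because $A_R-F_R\sim c|x|^{1+1/h}$. The profile $F$ of the unit ball is $F_1$.

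\section{Growth estimates}\label{S:growth}

In this section $k>1$, and $u$ is infinity-harmonic near $\overline B_R$ with $u(0)=0$. Define the open \emph{lens}
\[
 \mathcal L_k(\rho,\lambda)=\Bigl\{(x,z):\ |z|<\frac{\lambda\rho}k,\quad|x|^2-\frac{kz^2}{\lambda^2}<\Bigl(1-\frac1k\Bigr)\rho^2\Bigr\}\subset B_\rho\times\R .
\]
It increases with $\rho$. We say that $u$ satisfies $\PP_k(\rho,\lambda)$ if
\[
 S(x)\le\lambda\qquad\text{whenever }(x,u(x))\in\mathcal L_k(\rho,\lambda).
\]
The model is $U_\omega$. By \eqref{E:gamma}, its graph over $\{\varrho=\rho\}$ lies on the boundary of $\mathcal L_k(\rho,k\rho^{k-1})$.

\subsection{Gradient estimate}

\begin{prop}\label{P:grad}
Let $0<r_1<R$ and suppose that
\begin{equation}\label{E:hyp}
 M(r)\le r^k\quad\text{for }r_1\le r\le R,\qquad\text{and}\qquad\PP_k(R,kR^{k-1})\text{ holds}.
\end{equation}
Then $\PP_k(\rho,k\rho^{k-1})$ holds for $r_1<\rho\le R$.
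\end{prop}
\begin{proof}
Step 1. For $\eps>0$ and $q>q_0(z):=\max\{r_1,|z|^{1/k}\}$, set
\[
 c(q)=\Bigl(1-\frac1k\Bigr)q^2-\frac\eps{q-r_1},\qquad\Phi(q,z)=c(q)+\frac{z^2}{kq^{2k-2}} .
\]
Then $\Phi_q=2(1-1/k)\,q\,(1-z^2q^{-2k})+\eps(q-r_1)^{-2}>0$, and $\Phi\to\infty$ as $q\to\infty$.

Let $z=u(x)$ with $x\in\overline B_R$. If $|z|\le r_1^k$, then $\Phi\to-\infty$ as $q\downarrow q_0$. Otherwise $|z|\le|x|^k$ by \eqref{E:hyp}, and the limit is less than $|z|^{2/k}\le|x|^2$. So the equation $\Phi(q,z)=|x|^2$ defines a smooth function $q(x,z)>q_0(z)$ near the graph of $u$.

Let $K=\{x\in\overline B_R:q(x,u(x))\le R\}$. This set is compact, and the graph of $u$ over it lies in $\mathcal L_k(R,kR^{k-1})$. We claim that
\begin{equation}\label{E:claim}
 S\le kq^{k-1}\quad\text{on }K .
\end{equation}
This suffices: if $(x,u(x))\in\mathcal L_k(\rho,k\rho^{k-1})$, then $q(x,u(x))<\rho$ for small $\eps$.

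Step 2. Suppose that the maximum $t$ of $S/(kq^{k-1})$ on $K$ exceeds $1$. By \eqref{E:hyp} it is attained where $q<R$, hence in the interior of $K$. So Lemma~\ref{L:touch} applies to $G=tkq^{k-1}$. With $b=kt^2$ we have
\[
 |x|^2-\frac{bz^2}{G^2}=c(q),\qquad J:=\frac{q\Phi_q}{k-1}=\frac{qc'(q)}{k-1}-\frac{2bz^2}{G^2}>0 .
\]
Differentiating $\Phi(q,z)=|x|^2$ gives
\[
 J\,\frac{dG}G=2x\cdot dx-\frac{2bz}{G^2}\,dz .
\]
Along a characteristic, therefore, $J\dot G/G=2x\cdot e-2bz/G$ and $\dot e=2x^\perp/J$, where $x^\perp=x-(x\cdot e)e$. At a point where $\dot G=0$ we get
\[
 |x^\perp|^2=c-b(b-1)\frac{z^2}{G^2},\qquad\frac{J\ddot G}G=\frac{4|x^\perp|^2}J-2(b-1).
\]
The terms in $z$ cancel, leaving
\[
 \frac{J^2\ddot G}{2G}=2c-\frac{b-1}{k-1}\,qc'\le2c-qc'<0 .
\]
This contradicts Lemma~\ref{L:touch} and proves \eqref{E:claim}.
\end{proof}

\subsection{Persistence of maxima}

\begin{prop}\label{P:ridge}
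Assume \eqref{E:hyp}. If $r_1<r_0<R$ and $u(r_0\omega)=r_0^k$ for a unit vector $\omega$, then $u\ge U_\omega$ on $\{r_1\le\varrho\le r_0\}$. In particular $u(r\omega)=r^k$ for $r_1\le r\le r_0$.
\end{prop}
\begin{proof}
Step 1. We first prove the inequality on $\{\varrho=r_0,\ \theta\le L\}$. In any meridian half-plane let $x(\tau)=r_0\gamma(\tau)$. Take $\rho\in(r_0,R)$ and $\lambda=k\rho^{k-1}$, and put
\[
 z(\tau)=r_0^k-\frac{\lambda r_0}k(1-\cos\tau),\qquad\text{so that}\qquad z'=-\lambda|x'| .
\]
Then $kz/\lambda=r_0\cos\tau-\mu$, where $0<\mu:=r_0-r_0^k\rho^{1-k}\le(k-1)(\rho-r_0)$. By \eqref{E:gamma},
\[
 |x|^2-\frac{kz^2}{\lambda^2}\le\Bigl(1-\frac1k\Bigr)r_0^2+\frac{2r_0\mu}k\le\Bigl(1-\frac1k\Bigr)\bigl(r_0^2+2r_0(\rho-r_0)\bigr)<\Bigl(1-\frac1k\Bigr)\rho^2 .
\]
Given $\tau_1<\pi$, we also have $|kz/\lambda|<\rho$ on $[0,\tau_1]$ when $\rho$ is close to $r_0$. So $(x(\tau),z(\tau))$ stays in $\mathcal L_k(\rho,\lambda)$. By Proposition~\ref{P:grad}, $u(x(\tau))-z(\tau)$ is nondecreasing near each of its zeros. It vanishes at $\tau=0$, so it is nonnegative on $[0,\tau_1]$. Letting $\rho\downarrow r_0$ and then $\tau_1\uparrow\pi$ gives $u(x(\tau))\ge r_0^k\cos\tau$.

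Step 2. The bound $u\ge-|x|^k$ is not available in $B_{r_1}$, so we patch the barrier as in \cite{CGW}. Let $\mathcal V=\{\varrho<r_1\}$ and $\lambda_1=kr_1^{k-1}$. Put $W=U_\omega$ outside $\mathcal V$. For $x\in\mathcal V$ put
\[
 W(x)=\sup\{U_\omega(y)-\lambda_1\,\mathrm{length}(\Gamma)\},
\]
the supremum being over paths $\Gamma$ in $\overline{\mathcal V}$ from a point $y\in\del\mathcal V$ to $x$. Since $|DU_\omega|\le\lambda_1$ in $\overline{\mathcal V}$, we have $U_\omega-2\lambda_1\dist(\cdot,\del\mathcal V)\le W\le U_\omega$ there. Also $W$ is locally $\lambda_1$-Lipschitz in $\mathcal V$. Hence $W$ is continuous and
\[
 S_W(x)\le\lambda(x):=\max\{\lambda_1,|DU_\omega(x)|\}.
\]

Let $\mathcal D=\mathcal V\cup\{\varrho<r_0,\ \theta<L\}$. For $x\in\mathcal D$ and small $s$ we have $\max_{\overline B_s(x)}W\ge W(x)+\lambda(x)s$. In $\mathcal V$ this holds because every admissible path crosses $\del B_s(x)$. Elsewhere, follow the gradient line of $U_\omega$ upwards, or the axis if $\theta=0$; these curves stay outside $\mathcal V$. By Lemma~\ref{L:sub}, $W$ is a subsolution in $\mathcal D$.

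A point of $\del\mathcal D$ is either covered by Step 1, or has $\theta\ge L$ and $r_1\le|x|\le r_0$. In the second case $W=-|x|^k\le u$. By comparison, $W\le u$ in $\mathcal D$. On the rest of $\{r_1\le\varrho\le r_0\}$ the claim is immediate from \eqref{E:hyp}.
\end{proof}

\subsection{Monotonicity}

\begin{theorem}\label{T:mono}
Let $A>0$. Suppose that $M(R)\le AR^k$, that $\PP_k(R,kAR^{k-1})$ holds, and that $M(r_*)>Ar_*^k$ for some $r_*<R$. Then $r^{-k}M(r)$ is nonincreasing on $(0,r_*]$.
\end{theorem}
\begin{proof}
Let $r_1<r_*$ and let $A'>A$ be the maximum of $r^{-k}M(r)$ on $[r_1,R]$. It suffices to show that it is attained at $r_1$. Suppose it is attained at $r_0\in(r_1,R)$. Then $M$ is not linear on $[0,R]$, so by convexity
\[
 A'r_0^{k-1}=M(r_0)/r_0<M(R)/R\le AR^{k-1}.
\]
Hence $A'R'^{\,k-1}=AR^{k-1}$ for some $R'\in(r_0,R)$. Lenses with a given $\lambda$ increase with the radius, so $u/A'$ satisfies \eqref{E:hyp} with $R'$ in place of $R$. The value $M(r_0)$ is attained on $\del B_{r_0}$. Proposition~\ref{P:ridge}, applied to $u/A'$ or $-u/A'$, gives $M(r_1)=A'r_1^k$.
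\end{proof}

When $M(x,r)>0$, define the \emph{frequency}
\[
 N(x,r):=\inf\{k:\ \rho^{-k}M(x,\rho)\text{ is nonincreasing on }(0,r]\}\ge1 .
\]
It is nondecreasing in $r$ by definition. It is also finite:
\begin{equation}\label{E:N}
 N(x,R)\le\frac{R\,\Lip(u;B_R(x))}{M(x,R)} .
\end{equation}
To see this, take $x=0$, let $k$ exceed the right-hand side, and put $A=M(R)/R^k$. Then $\PP_k(R,kAR^{k-1})$ is trivial. For $r<R$ close to $R$ we have $M(r)\ge M(R)-(R-r)\Lip(u;B_R)>Ar^k$, so Theorem~\ref{T:mono} applies.

By \eqref{E:N}, a solution that is constant near the centre of a ball is constant in the ball. So $M(x,r)>0$ for all $x$ and $r$ if $u$ is nonconstant and its domain is connected.

\section{The critical set}\label{S:crit}

\subsection{The case of equality}

An entire infinity-harmonic function $v$ with $v(0)=0$ will be called \emph{extremal of order $k$}, where $k>1$, if $M_v(r)=r^k$ for all $r>0$. It is not required to be homogeneous. Its \emph{spine} is
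\[
 E(v):=\{y:\ M_v(y,r)=r^k\text{ for all }r>0\}.
\]

\begin{lemma}\label{L:entire}
Let $v$ be a nonconstant entire solution with $v(0)=0$, and let $r^{-k}M(r)$ be nonincreasing on $(0,\infty)$ for some $k>1$. Then $\PP_k(\rho,kM(\rho)/\rho)$ holds for every $\rho>0$.
\end{lemma}
\begin{proof}
Let $k'>k$ and $A=M(\rho)/\rho^{k'}$. By \eqref{E:slope}, $S\le CR^{k-1}$ in $B_R$ for $R\ge1$. So for large $R$ the function $v/A$ satisfies \eqref{E:hyp} with exponent $k'$ and $r_1=\rho$. Proposition~\ref{P:grad} gives $\PP_{k'}(\rho',k'A\rho'^{\,k'-1})$ for $v$ and every $\rho'>\rho$. Let $\rho'\downarrow\rho$ and $k'\downarrow k$, recalling that lenses are defined by strict inequalities.
\end{proof}

\begin{lemma}\label{L:rigid}
Let $v_j$ be solutions in balls that exhaust $\R^d$, converging locally uniformly to a nonconstant $v$. Suppose that $y_j\to y$ and $N_{v_j}(y_j,r)\to k>1$ for every $r>0$. Then $r^{-k}M_v(y,r)$ is a positive constant.
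\end{lemma}
\begin{proof}
We may assume $y_j=y=0$ and $v_j(0)=0$. Write $M=M_v$. In the limit, $r^{-k}M(r)$ is nonincreasing. Suppose that $r_*^{-k}M(r_*)>R^{-k}M(R)$ for some $r_*<R$, and let $\lambda=kM(R)/R$. By Lemma~\ref{L:entire}, $v$ satisfies $\PP_k(R,\lambda)$.

Choose $R'<R$ close to $R$, and then $k'<k$ and $\lambda'>\lambda$ close to $k$ and $\lambda$. Put $A'=\lambda'/(k'R'^{\,k'-1})$. We can arrange that
\[
 \overline{\mathcal L_{k'}(R',\lambda')}\subset\mathcal L_k(R,\lambda),\qquad M(r_*)>A'r_*^{k'} .
\]
Moreover $M(R')\le R'M(R)/R=\lambda R'/k<A'R'^{\,k'}$. For large $j$ both strict inequalities hold for $v_j$, and by \eqref{E:usc} so does $\PP_{k'}(R',\lambda')$. Theorem~\ref{T:mono} gives $N_{v_j}(0,r_*)\le k'$, a contradiction.
\end{proof}

Let $v$ be extremal of order $k$. Define the compact sets of \emph{ridge} and \emph{valley directions}
\[
 \mathcal R^\pm=\{\omega:\ |\omega|=1,\ v(t\omega)=\pm t^k\text{ for all }t>0\},\qquad\mathcal R=\mathcal R^+\cup\mathcal R^- .
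\]
By Lemma~\ref{L:entire}, $v$ satisfies \eqref{E:hyp} for all $r_1<R$. Proposition~\ref{P:ridge} then has two consequences.
\begin{itemize}
\item[(a)] If $|x_j|\to\infty$ and $v(x_j)=\pm|x_j|^k$, then every limit point of $x_j/|x_j|$ lies in $\mathcal R^\pm$. In particular $\mathcal R\ne\emptyset$.
\item[(b)] If $\omega\in\mathcal R^\pm$, then $\pm v\ge U_\omega$ in $\R^d$. In particular a ridge and a valley make an angle of at least $L$.
\end{itemize}
The key fact is that each ridge is held in place by valleys at exactly this angle.

\begin{lemma}[Balancing]\label{L:bal}
Let $\omega\in\mathcal R^\pm$, and let $\mathcal N$ be the set of vectors of $\mathcal R^\mp$ at angle $L$ from $\omega$. Then $(\cos L)\,\omega$ lies in the convex hull of $\mathcal N$.
\end{lemma}
\begin{proof}
Take $\omega\in\mathcal R^+$ and write $U=U_\omega$. If the claim fails, there is $e\perp\omega$ with $e\cdot\omega'<0$ for all $\omega'\in\mathcal N$; this includes the case $\mathcal N=\emptyset$. By (a), every sufficiently distant point with $\theta=L$ and $v=U$ has $x\cdot e<0$. After replacing $v$ by $s^{-k}v(s\,\cdot)$ with $s$ large, this holds for $|x|\ge1/2$.

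Let $B$ be a small ball centred at $\omega$. By Lemma~\ref{L:bony}, a contact point of $v$ and $U$ in $\overline B$ that is off the axis propagates along its curve $\varrho=\text{const}$ to the cone $\theta=L$. This curve stays in one meridian half-plane. So such a point has $x\cdot e<0$, and the formula for $DU$ gives $e\cdot DU>0$ there.

For $K>0$ and small $t>0$ consider the following subsolutions in $B$:
\[
 W_t(x)=\bigl(1-(k-1)t\bigr)\,U(x+t\omega-tKe)-t .
\]
As $U\in C^1$, we have $W_t=U+t\psi+o(t)$ uniformly, where
\[
 \psi=\omega\cdot DU-(k-1)U-1-K\,e\cdot DU .
\]
On the axis, $\psi(r\omega)=kr^{k-1}-(k-1)r^k-1$. This vanishes at $r=1$ and is negative otherwise. By compactness we can fix $K$ so large that $\psi<0$ on all of $\del B\cap\{v=U\}$. Since $v\ge U$, there is $\eta>0$ such that $W_t\le v-\eta t$ on $\del B$ for small $t$. Comparison gives $W_t(\omega)\le1-\eta t$, whereas $W_t(\omega)=1+o(t)$.
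\end{proof}

\begin{prop}\label{P:spine}
If $v$ is extremal of order $k$, then $E(v)$ lies in a linear subspace of dimension at most $d-2$. If $k$ is not a planar order, then $d\ge3$ and the dimension is at most $d-3$.
\end{prop}
\begin{proof}
For $y\in E(v)$ and $\omega\in\mathcal R$ we have $t^k\le|v(y)|+|t\omega-y|^k$. Letting $t\to\infty$ and using $k>1$, we get $y\cdot\omega\le0$. So $E(v)$ lies in the convex cone
\[
 \mathcal K=\{y:\ y\cdot\omega\le0\text{ for all }\omega\in\mathcal R\}.
\]
Take $y$ in the relative interior of $\mathcal K$, and let $\mathcal R_0=\mathcal R\cap y^\perp$. Every vector of $\mathcal R_0$ is orthogonal to all of $\mathcal K$.

Let $\mu=\max_{\mathcal R}y\cdot\omega\le0$. Lemma~\ref{L:bal}, applied at a maximum point, gives $\mu\cos L\le\mu$. Hence $\mu=0$ and $\mathcal R_0\ne\emptyset$. For $\omega\in\mathcal R_0$, every vector with positive weight in the convex combination of Lemma~\ref{L:bal} is again in $\mathcal R_0$. So $\mathcal R_0$ contains two vectors at angle $L\in(0,\pi)$, and $\dim\mathcal K\le d-2$.

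Suppose that $\dim\mathcal K=d-2$. Then $\mathcal R_0$ lies in the plane $\mathcal K^\perp$, and balancing forces each of its vectors to have neighbours of the opposite type on both sides. Thus $\mathcal R_0$ contains directions of alternating type at the angles $0,L,2L,\dots$ from a given one. Choose the integer $j$ with $2\pi-L<(2j+1)L\le2\pi+L$. By (b), $|(2j+1)L-2\pi|\ge L$. Hence $L=\pi/j$, and $k$ is planar by \eqref{E:L}.
\end{proof}

\subsection{Covering estimate}

\begin{prop}\label{P:cover}
Let $I\subset(1,\infty)$ be a compact interval. Put $m=d-2$; if $d\ge3$ and $I$ contains no planar order, we may take $m=d-3$. Let $u$ be a nonconstant solution in $B_3$, and let
\[
 \mathcal Z=\{x\in B_1:\ N(x,\rho)\in I\text{ for all }\rho\le1\}.
\]
For $\eps>0$ and $0<r\le1$, the set $\mathcal Z$ can be covered by $C(d,I,\eps)\,r^{-m-\eps}$ balls of radius $r$.
\end{prop}
\begin{proof}
Step 1. Fix $\sigma\in(0,1)$. For $\eta\in(0,1)$, call a radius $r$ \emph{good} for $x\in\mathcal Z$ if
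\[
 r\le\eta\qquad\text{and}\qquad N(x,r/\eta)-N(x,\eta r)\le\eta .
\]
We claim that there is $\eta=\eta(d,I,\sigma)$ with the following property. If $r$ is good for $x$, then the points of $\mathcal Z\cap B_r(x)$ for which $r$ is good lie within $\sigma r$ of an $m$-plane.

Otherwise take counterexamples $u_j,x_j,r_j$ with $\eta_j\to0$, and put
\[
 v_j=\bigl(u_j(x_j+r_j\,\cdot)-u_j(x_j)\bigr)\big/M_{u_j}(x_j,r_j).
\]
Then $M_{v_j}(1)=1$, and $M_{v_j}(r)\le r^{\max I}$ for $1\le r\le1/\eta_j$. Along a subsequence, $v_j\to v$ and $N_{v_j}(0,r)\to k\in I$ for all $r$. By Lemma~\ref{L:rigid}, $v$ is extremal of order $k$. By Proposition~\ref{P:spine}, $E(v)$ lies in an $m$-plane $\Pi$.

By assumption, there are rescaled points $y_j\in B_1$ for which the radius $1$ is good and $\dist(y_j,\Pi)\ge\sigma$. Along a subsequence, $y_j\to y$ and $N_{v_j}(y_j,r)\to k'\in I$ for all $r$. Lemma~\ref{L:rigid} gives $M_v(y,r)=cr^{k'}$. Comparing with $M_v(0,r)$ as $r\to\infty$, we find $k'=k$ and $c=1$. So $y\in E(v)\subset\Pi$, a contradiction.

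Step 2. We now count as in \cite{CNV}. Since $N(x,\cdot)$ is monotone with values in $I$, at most $Q=Q(I,\sigma,\eta)$ of the radii $\sigma^i$, $i\ge0$, fail to be good for a given $x$. Fix an integer $l$, and split $\mathcal Z$ into at most $(l+1)^Q$ classes according to the set of bad indices $i<l$.

Consider one class and a ball of radius $\sigma^i$ centred in it. The part of the class in this ball is covered by $C_d\sigma^{-d}$ balls of radius $\sigma^{i+1}$ centred in the class. If $i$ is good, Step 1 shows that $C_d\sigma^{-m}$ balls suffice. Hence $\mathcal Z$ is covered by
\[
 C_d\,(l+1)^Q\sigma^{-dQ}\,(C_d\sigma^{-m})^l
\]
balls of radius $\sigma^l$. It remains to choose $\sigma$ with $C_d\le\sigma^{-\eps/2}$.
\end{proof}

\subsection{Dimension bounds. Proof of Theorems \ref{T:crit} and \ref{T:order}}

Step 1. Let $k=\lim_{r\to0}N(x,r)$, which is finite by \eqref{E:N}. If $k>1$, every sequence of rescalings $(u(x+r_j\cdot)-u(x))/M(x,r_j)$ with $r_j\to0$ has a subsequence converging to an extremal function of order $k$, by Lemma~\ref{L:rigid}. Hence $M(x,2r)/M(x,r)\to2^k$. The same holds if $k=1$, because the quotient lies between $2$ and $2^{N(x,2r)}$. So $\kappa(x)$ exists and equals $k$. This is Theorem~\ref{T:order}(i).

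Step 2. Suppose that $0<\osc_{B_4}u\le\Lambda\osc_{B_1}u$, and let $x\in B_1$. Then $M(x,2)\ge\frac12\osc_{B_1}u$, and $\Lip(u;B_3)\le\osc_{B_4}u$ by \eqref{E:slope}. So \eqref{E:N} gives $N(x,2)\le4\Lambda$. If $x$ is critical, then $N(x,\rho)\ge\kappa(x)\ge1+\alpha$. Proposition~\ref{P:cover} with $I=[1+\alpha,4\Lambda]$ gives the volume estimate. A nonconstant solution in a connected set is nonconstant in every ball, so this estimate applies locally and yields the dimension bound. Theorem~\ref{T:crit} is proved.

Step 3. Suppose that $\kappa(x)>1$ is not planar. By Step 1 and Proposition~\ref{P:spine}, $d\ge3$. There is a compact interval $I\subset(1,\infty)$, with rational endpoints and free of planar orders, that contains $N(x,\rho)$ for all small $\rho$. After rescaling a small ball with rational centre and radius, $x$ belongs to the set $\mathcal Z$ of Proposition~\ref{P:cover} with $m=d-3$. Only countably many such sets occur, which proves Theorem~\ref{T:order}(ii). The same argument with $m=d-2$ bounds the dimension of $\{\kappa>1\}$ without any use of $C^{1,\alpha}$ regularity.

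Step 4. For $4/3<k\le3/2$ we have $\pi(1-1/\sqrt3)\le L<\pi/2$, so $0<\cos L<1/3$. Proposition~\ref{P:tetra} gives a $k$-homogeneous solution in $\R^3$, and Aronsson's example covers $k=4/3$. Regard the solution with $k=3/2$ as a function on $\R^3\times\R^{d-3}$. It has this nonplanar order on all of $\{0\}\times\R^{d-3}$. This proves Theorem~\ref{T:order}(iii). \qed

\section{Asymptotic behaviour on bounded domains}\label{S:par}

\subsection{Decay rate. Proof of Theorem \ref{T:decay}}

Let $u$ solve \eqref{E:dir}, and extend it by zero outside $\Omega$. The parabolic counterpart of Proposition~\ref{P:grad} is the following.

\begin{lemma}\label{L:lip}
If $t^\beta|u|\le A_R$ for $0\le t\le T$, then $\Theta:=Y_R^{-1}(t^\beta u)$ is $1$-Lipschitz in $x\in\R^d$ for each $t\le T$.
\end{lemma}
\begin{proof}
By increasing $R$ slightly and passing to the limit, we may assume $t^\beta|u|<A_R$. The function $\Theta$ is uniformly continuous, and it equals $R$ if $t=0$ or $x\notin\Omega$. Suppose that the claim fails. Then for some $\eta>0$ and all $\eps>0$ the function
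\[
 \Theta(x,t)-\Theta(y,s)-|x-y|-\frac{(t-s)^2}{2\eps}-\frac\eta{T-t}-\frac\eta{T-s}
\]
attains a positive maximum, bounded away from zero. For small $\eps$, a maximum point has $x\ne y$ and $s,t>0$.

If $x\in\Omega$, freeze $(y,s)$. Since $Y_R$ is decreasing, $u$ is touched from below at $(x,t)$ by a function as in \eqref{E:resid}. This gives
\[
 \frac{t-s}\eps+\frac\eta{(T-t)^2}\le0 .
\]
If $x\notin\Omega$, the same holds with equality, because $\Theta(x,\cdot)$ is constant. Freezing $(x,t)$ instead, we get in the same way
\[
 \frac{t-s}\eps-\frac\eta{(T-s)^2}\ge0 .
\]
These inequalities are incompatible.
\end{proof}

We now prove the theorem. Fix $T>0$. The maximum of $t^\beta|u|$ over $\overline\Omega\times[0,T]$ is positive; write it as $A_R$. After changing the sign of $u$ if necessary, $t_0^\beta u(x_0,t_0)=A_R$ at some point. Then $\Theta(x_0,t_0)=0$, so Lemma~\ref{L:lip} gives $\Theta(x,t_0)\le|x-x_0|$. This means
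\begin{equation}\label{E:ball}
 B_R(x_0)\subset\Omega,\qquad t_0^\beta u(\cdot,t_0)\ge F_R(\cdot-x_0).
\end{equation}
If $t_0<T$, compare $u$ with $t^{-\beta}F_R(x-x_0)$ in $(\Omega\cap B_{2R}(x_0))\times(t_0,T)$. On $\del\Omega$ the barrier is nonpositive. On $\del B_{2R}(x_0)$ it equals $-t^{-\beta}A_R\le u$. So in all cases $T^\beta u(x_0,T)\ge A_R$.

Thus $t^\beta\|u(t)\|_\infty$ is positive and nondecreasing. By \eqref{E:ball} it is at most $A_{R_\Omega}$, where $R_\Omega$ is the inradius of $\Omega$. Lemma~\ref{L:lip} with $R=R_\Omega$ gives the uniform Lipschitz bound. \qed

\subsection{Stable profiles. Proof of Theorem \ref{T:stable}}

By scaling we take $\Omega=B_1$, so that $F=F_1$.

Step 1. Let $V$ be a profile with $\max|V|=V(x_0)=A_R$. Apply Lemma~\ref{L:lip} to $(1+t)^{-\beta}V$ and let $t\to\infty$. We find that $Y_R^{-1}(V)$ is $1$-Lipschitz. Hence
\begin{equation}\label{E:prof}
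 B_R(x_0)\subset B_1,\qquad V\ge F_R(\cdot-x_0).
\end{equation}
If $R=1$, then $Y_1^{-1}(V)$ vanishes at the origin and equals $1$ on $\del B_1$. So it equals $|x|$, and $V=F$.

Step 2. We claim that if in addition $\min V>-A_R$, then $R=1$. Suppose $R<1$, and put $w=F_R(\cdot-x_0)$. Apply Lemma~\ref{L:bony} with $b=\beta$. A contact point $x\ne x_0$ of $V$ and $w$ propagates outwards along the ray from $x_0$. The contact cannot reach $\del B_{2R}(x_0)$, where $w=-A_R$. So it reaches $\del B_1$, at a point where $w=0$, that is, at a point of $\del B_R(x_0)\cap\del B_1$. There is at most one such point.

Let $B=B_{R/2}(x_0)$. We have shown that $V>w$ on $\del B$, except possibly at one point $x_0+Re/2$ with $|e|=1$. At that point $e\cdot Dw<0$. Hence $w(\cdot+se)<V$ on $\del B$ for some $s\in(0,R/2)$. The same holds for $\tilde w=F_{R'}(\cdot-x_0+se)$ if $R'>R$ is close to $R$.

Both $V$ and $\tilde w$ are positive on $\overline B$. For large $t_0$, comparison in $B\times(0,\infty)$ therefore gives $(t_0+t)^{-\beta}\tilde w\le(1+t)^{-\beta}V$. Letting $t\to\infty$, we obtain $A_{R'}=\max_B\tilde w\le A_R$, which is false.

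Step 3. Now let $V\ne\pm F$ be any profile. After a change of sign, \eqref{E:prof} holds with $R<1$ and $\max|V|=A_R$. Choose $R'\in(R,1)$ and $x'$ with $B_{R'}(x')\subset B_1$, and put
\[
 u_0=\max\{V,\ F_{R'}(\cdot-x')\}.
\]
This function vanishes on $\del B_1$. By \eqref{E:prof} it tends uniformly to $V$ as $(R',x')\to(R,x_0)$. Near and outside $\del B_{2R'}(x')$ the second entry is less than $-A_R\le V$. So $(1+t)^{-\beta}u_0$ is a subsolution, and the solution $u$ of \eqref{E:dir} lies above it.

For $\sigma\ge1$, the function $u_\sigma(x,t)=\sigma^\beta u(x,\sigma(1+t)-1)$ is thus a solution with $u_\sigma(\cdot,0)\ge u_0$. Hence $u_\sigma\ge u$, which says that $(1+t)^\beta u$ is nondecreasing in $t$. By Theorem~\ref{T:decay} it converges uniformly to a function $\tilde V\ge u_0$. Since $u_\sigma\to(1+t)^{-\beta}\tilde V$ as $\sigma\to\infty$, the limit is a profile. Moreover
\[
 \max\tilde V\ge A_{R'}>A_R\ge-\min\tilde V .
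\]
Steps 1 and 2 give $\tilde V=F$. In particular $V$ is unstable.

Step 4. Finally, $\del_RF_R=(h+1)\beta\,Y(|x|)-|x|Y'(|x|)>0$ on $\overline B_1$ at $R=1$. So for small $\eps$, all data sufficiently close to $F$ lie between $F_{1-\eps}$ and $F_{1+\eps}$. By comparison, so does $(1+t)^\beta u(t)$ for all $t$. Hence $F$ is stable, and so is $-F$. \qed

\section{Comments and extensions}

\noindent$\bullet$ We have not shown that $\mathcal C(u)$ is rectifiable or has locally finite $(d-2)$-dimensional measure. The planar theorem of \cite{X} and the linear estimate of \cite{NV} are stronger in this respect. By Proposition~\ref{P:tetra}, a proof for $d\ge3$ cannot rely on discreteness of the set of frequencies.

\smallskip
\noindent$\bullet$ The full set of vanishing orders in $\R^3$ remains to be found. Lemma~\ref{L:bal} attaches a balanced configuration on the sphere to each order greater than one. Proposition~\ref{P:tetra} reverses this for a family of tetrahedra.

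\smallskip
\noindent$\bullet$ Theorem~\ref{T:decay} shows that all limit points of $t^\beta u(t)$ have the same nonzero norm. We do not know whether the limit point is unique for all sign-changing data.

\smallskip
\noindent$\bullet$ The method needs the same special solution to be exact in the gradient bound and in the barrier. This fails for the $p$-Laplacian, where rotation about an axis adds a first-order term.

\begin{thebibliography}{CGW}

\bibitem[AJK]{AJK} G. Akagi, P. Juutinen, R. Kajikiya, Asymptotic behavior of viscosity solutions for a degenerate parabolic equation associated with the infinity-Laplacian, \emph{Math. Ann.} 343 (2009).

\bibitem[AX]{AX} B. Andrews, C. Xiong, Gradient estimates via two-point functions for elliptic equations on manifolds, \emph{Adv. Math.} 349 (2019).

\bibitem[A1]{A1} G. Aronsson, On the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$, \emph{Ark. Mat.} 7 (1968).

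\bibitem[A2]{A2} G. Aronsson, On certain singular solutions of the partial differential equation $u_x^2u_{xx}+2u_xu_yu_{xy}+u_y^2u_{yy}=0$, \emph{Manuscripta Math.} 47 (1984).

\bibitem[BC]{BC} Ph. B\'enilan, M. G. Crandall, Regularizing effects of homogeneous evolution equations, in \emph{Contributions to Analysis and Geometry}, Johns Hopkins Univ. Press, 1981.

\bibitem[Bo]{Bo} J.-M. Bony, Principe du maximum, in\'egalit\'e de Harnack et unicit\'e du probl\`eme de Cauchy pour les op\'erateurs elliptiques d\'eg\'en\'er\'es, \emph{Ann. Inst. Fourier} 19 (1969).

\bibitem[CNV]{CNV} J. Cheeger, A. Naber, D. Valtorta, Critical sets of elliptic equations, \emph{Comm. Pure Appl. Math.} 68 (2015).

\bibitem[C]{C} M. G. Crandall, A visit with the $\infty$-Laplace equation, in Lecture Notes in Math. 1927, Springer, 2008.

\bibitem[CGW]{CGW} M. G. Crandall, G. Gunnarsson, P. Wang, Uniqueness of $\infty$-harmonic functions and the eikonal equation, \emph{Comm. Partial Differential Equations} 32 (2007).

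\bibitem[E]{E} L. C. Evans, Estimates for smooth absolutely minimizing Lipschitz extensions, \emph{Electron. J. Differential Equations} 1993, No. 3.

\bibitem[ES]{ES} L. C. Evans, O. Savin, $C^{1,\alpha}$ regularity for infinity harmonic functions in two dimensions, \emph{Calc. Var. Partial Differential Equations} 32 (2008).

\bibitem[J]{J} R. Jensen, Uniqueness of Lipschitz extensions: minimizing the sup norm of the gradient, \emph{Arch. Rational Mech. Anal.} 123 (1993).

\bibitem[LS]{LS} Ph. Lauren\c cot, C. Stinner, Refined asymptotics for the infinite heat equation with homogeneous Dirichlet boundary conditions, arXiv:1004.4418.

\bibitem[Mo]{Mo} L. Modica, A gradient bound and a Liouville theorem for nonlinear Poisson equations, \emph{Comm. Pure Appl. Math.} 38 (1985).

\bibitem[NV]{NV} A. Naber, D. Valtorta, Volume estimates on the critical sets of solutions to elliptic PDEs, \emph{Comm. Pure Appl. Math.} 70 (2017).

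\bibitem[ON]{ON} B. O'Neill, \emph{Semi-Riemannian Geometry}, Academic Press, 1983.

\bibitem[OA]{OA} OpenAI, Uniform interior $C^{1,\alpha}$ estimates for infinity-harmonic functions, preprint, October 2026, \texttt{github.com/openai/math}.

\bibitem[PV]{PV} M. Portilheiro, J. L. V\'azquez, Degenerate homogeneous parabolic equations associated with the infinity-Laplacian, arXiv:1009.3166.

\bibitem[X]{X} K. Xu, Infinity-harmonic functions and inverse mean curvature flow clusters, arXiv:2607.06698.

\bibitem[Z]{Z} Y. R.-Y. Zhang, An Almgren-type formula for planar $p$-harmonic functions, arXiv:2608.30847.

\end{thebibliography}

\end{document}
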